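\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{A sharp speed limit for fully localised three-dimensional gravity-capillary solitary waves on water of infinite depth}
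\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fully localised gravity-capillary solitary waves on water of infinite depth are known to exist at speeds just below the minimum phase speed of linear waves. We prove that there are none at any speed above it. The waves may have arbitrary amplitude, need not be symmetric and may overhang; they are assumed to decay like $r^{-1-\alpha}$ for some $\alpha>0$. We show that the Fourier transform of such a wave continues holomorphically to a complex cone, in which the dispersion curve joins its real part to the origin. The absence of a wake then forces the kinetic energy to vanish.
\end{abstract}

\section{Introduction}

This article concerns the steady irrotational motion of an infinitely deep body of water under gravity and surface tension. We choose units in which the density, the acceleration due to gravity and the coefficient of surface tension are all equal to one. The coordinates $(x,y,z)$ move with speed $c>0$ in the $x$-direction, $y$ points upwards and $X=(x,z)$. The velocity potential $\varphi$ and the fluid domain $\Omega$ satisfy
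\begin{align}
\Delta\varphi&=0 &&\text{in }\Omega, \label{WW1}\\
\partial_n\varphi&=cn_1 &&\text{on }S, \label{WW2}\\
c\varphi_x-\tfrac12|\nabla\varphi|^2-y-\dv_S n&=P &&\text{on }S, \label{WW3}
\end{align}
where $S=\partial\Omega$, $n=(n_1,n_2,n_3)$ is the outward unit normal and $P$ is an applied pressure. Solitary waves correspond to $P=0$. We write $\jb{\cdot}=(1+|\cdot|^2)^{1/2}$.

\begin{definition}\label{def:loc}
A solution of \eqref{WW1}--\eqref{WW3} is \emph{fully localised} if $\Omega$ is a smooth connected open set which coincides outside a ball with a set $\{y<\eta(X)\}$, the functions $\eta$ and $\nabla\varphi$ are smooth with bounded derivatives of all orders, and
\begin{equation}
|\eta(X)|\lesssim\jb{X}^{-1-\alpha},\qquad|\nabla\varphi(x,y,z)|\lesssim\jb{(x,y,z)}^{-1-\alpha}\label{decay}
\end{equation}
for some $\alpha>0$.
\end{definition}

The exponent $1$ is the threshold for square integrability in the plane. The bounds on the derivatives follow from Schauder estimates as soon as $\nabla\eta$ and $\nabla\varphi$ are bounded and uniformly H\"older continuous.

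Linear wave trains with wave number $\kappa$ have phase speed $(\kappa+\kappa^{-1})^{1/2}$, whose minimum is $c_{\min}=\sqrt2$. Buffoni, Groves \& Wahl\'en \cite{BGW22} constructed fully localised solitary waves for every $c<c_{\min}$ sufficiently close to $c_{\min}$. Our main result is a converse.

\begin{theorem}\label{thm:main}
Suppose that $c^2>2$. Every fully localised solution of \eqref{WW1}--\eqref{WW3} with $P=0$ is trivial, that is $\Omega=\{y<0\}$ and $\varphi$ is constant.
\end{theorem}

The bound $c\le c_{\min}$ is optimal, because the waves in \cite{BGW22} satisfy Definition \ref{def:loc} (see Proposition \ref{prop:sharp}). The theorem explains why the computed families of waves (P\u{a}r\u{a}u, Vanden-Broeck \& Cooker \cite{PVC05}, Wang \& Milewski \cite{WM12}) all lie below $c_{\min}$. It also excludes isolated `embedded' solitary waves, whose wakes would cancel for exceptional speeds and shapes. We make no claim about the single speed $c=c_{\min}$, or about solutions which decay more slowly than \eqref{decay}.

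Theorem \ref{thm:main} is deduced from an identity which also covers forced flows.

\begin{theorem}\label{thm:identity}
Suppose that $c^2>2$. Every fully localised solution of \eqref{WW1}--\eqref{WW3} for which $P$ has compact support satisfies
\begin{equation}
\int_\Omega|\nabla\varphi|^2+c^2\int_SPn_2\dd S=0.\label{identity}
\end{equation}
\end{theorem}

A smooth submerged body is a compact component of $S$ on which \eqref{WW3} merely defines $P$. The second integral in \eqref{identity} is the upward force which the water exerts on the body or pressure patch. No load which is supported by the water can therefore move faster than $c_{\min}$ with a fully localised flow.

Let us describe the proof. With $k=(k_1,k_3)$ and $\kappa=(k_1^2+k_3^2)^{1/2}$, the equations imply that
$$
g(k)\hat\eta(k)=M_2(k)\hat G(k),\qquad g(k)=1+\kappa^2-\frac{c^2k_1^2}{\kappa},
$$
where $G$ collects the nonlinear terms and $M_2$ is an explicit symbol (Section \ref{sec:form}). For $c^2>2$ the real zeros of $g$ form two ovals, and the right-hand side must vanish on them. This gives no immediate contradiction. The ovals stay away from the origin, and only at the origin is $\hat G$ related to a quantity with a sign.

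We therefore pass to complex wave vectors. The function $g$ is holomorphic in the cone
$$
\CC=\{k\in\C^2:|\im k|<|\re k|\}=\{k\in\C^2:\re(k_1^2+k_3^2)>0\},
$$
and its zero set $Z\subseteq\CC$ contains an arc, with $k_1$ real and $k_3$ imaginary, which joins an oval to the origin. Solitary waves on deep water decay only algebraically, so it is not evident that $\hat\eta$ or $\hat G$ can be evaluated on this arc. We show in Section \ref{sec:anal} that they are holomorphic near $\R^2\setminus\{0\}$, and in Section \ref{sec:cont} that they continue to the whole of $\CC$, without a pole on $Z$. The continuation rests upon a geometric fact which holds for $c^2>2$: the function $|\im k|/|\re k|$ has no critical points on the non-real part of $Z$. It follows that $M_2\hat G$ vanishes along the arc. In Section \ref{sec:limit} we compute its limit at the origin and obtain \eqref{identity}. No smallness of the wave is needed, because the small parameter in each step is the size of a region of integration in frequency space.

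Our result complements the existence theories in \cite{BGW22} and, for finite depth, by Groves \& Sun \cite{GS08} and Buffoni \emph{et al.}\ \cite{BGSW13,BGW18}. Earlier nonexistence theorems are of a different kind. Hur \cite{Hur12} and Ifrim \& Tataru \cite{IT20} treat two-dimensional waves in the absence of surface tension or of gravity. In three dimensions Craig \cite{Craig02} excluded gravity waves of one sign, and Lokharu \& Nilsson \cite{LN26} recently excluded fully localised pure gravity waves by an anisotropic Pohozaev identity. With surface tension their identity rules out certain shapes, such as radial ones, but does not restrict the speed. Sufficiently small and localised gravity-capillary waves are ruled out by the dispersive estimates of Deng \emph{et al.}\ \cite{DIPP17}. Wheeler \cite{Wheeler18} showed, for $\eta=O(|X|^{-2-\alpha})$, that the far field of a solitary wave is a dipole whose moment is determined by the kinetic energy. Lemma \ref{lem:dipole} is a version of his identity.

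The idea of evaluating the nonlinearity along the dispersion curve as $k\to0$ was used by Gravejat \cite{Gravejat03} and Mari\c{s} \cite{Maris08} for supersonic waves of nonlinear Schr\"odinger equations, where the \emph{real} curve passes through the origin. Analytic continuation of the wave amplitude appears in Krein's theorem that a thin ship of finite size has positive wave resistance (see Wehausen \cite{Wehausen73}); that problem is linear and the amplitude is an entire function. We also draw on the bootstrap argument of Agmon \cite{Agmon75}, and Lemma \ref{lem:local} is a nonlocal relative of Zerner's extension theorem \cite{Zerner71}.

\section{Formulation}\label{sec:form}

In this section we rewrite the problem as a quadratic equation involving a Fourier multiplier and study its symbol. We fix a solution as in Theorem \ref{thm:identity}. By interpolation we may decrease $\alpha$ so that $\alpha<1$ and all derivatives of $\eta$ and $\nabla\varphi$ also satisfy \eqref{decay}. We normalise $\varphi$ to vanish at infinity. A prime denotes the horizontal part of a vector.

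Modify $\eta$ on a bounded set so that $|\eta|\le\frac14$, and let $\tilde\varphi$ be a smooth function on the closure of $\tilde\Omega=\{y<\eta\}$ which equals $\varphi$ outside a ball. Choose a smooth function $\chi_0(y)$ with $|\mathrm{d}\chi_0/\mathrm{d}y|\le2$ which equals $1$ near $y=0$ and vanishes for $y\le-1$. With $h=\chi_0(y)\eta(X)$, the map $\Theta(x,y,z)=(x,y+h,z)$ takes $\Sigma=\{y<0\}$ onto $\tilde\Omega$. Define
$$
u=\tilde\varphi\circ\Theta,\qquad v=(\nabla\tilde\varphi)\circ\Theta,\qquad V=\big((1+h_y)v_1,\ v_2-v'\cdot\nabla'h,\ (1+h_y)v_3\big).
$$
The flux of $V$ through a surface equals the flux of $\nabla\tilde\varphi$ through its image under $\Theta$. The functions $\dv V$ and $V_2|_{y=0}+c\eta_x$ have compact support.

For large $r$ let $\Omega_r$, $\tilde\Omega_r$ and $\Sigma_r$ be the parts of $\Omega$, $\tilde\Omega$ and $\Sigma$ in which $|X|<r$ and $y>-r$. Write $\partial\Omega_r=S_r\cup\Gamma_r$ with $S_r\subseteq S$, and let $\nu$ be the outward normal on $\Gamma_r$. Since
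$$
\int_{\Gamma_r}\partial_\nu\varphi=-c\int_{S_r}n_1=c\int_{|X|<r}\eta_x,
$$
the integrals of $\dv V$ over $\Sigma$ and of $V_2|_{y=0}+c\eta_x$ over $\R^2$ are equal. There is thus a smooth, compactly supported vector field $f$ on $\overline\Sigma$ with $\dv f=\dv V$ and $f_2=V_2+c\eta_x$ at $y=0$. Setting $F=\nabla u-V+f$, one finds that
\begin{align}
\Delta u&=\dv F, &&y<0,\label{flat1}\\
u_y&=F_2-c\eta_x, &&y=0,\label{flat2}\\
\eta-\Delta'\eta-cu_x&=B+\dv'Y, &&y=0.\label{flat3}
\end{align}
Here $v=\nabla u-A$, $J=(1+|\nabla'\eta|^2)^{-1/2}-1$ and
\begin{gather*}
A=v_2\nabla h,\qquad F'=v_2\nabla'h-h_yv'+f',\qquad F_2=v\cdot\nabla h+f_2,\\
B=-\big(cA_1+\tfrac12|v|^2\big)\big|_{y=0}+f_0,\qquad Y=J\nabla'\eta,\qquad J=-\tfrac12\big(|\nabla'\eta+Y|^2+J^2\big),
\end{gather*}
for some $f_0\in C_0^\infty(\R^2)$.

Choose $d\ge1$ so that $f$, and hence $F$, vanishes for $y\le-d$. We regard
$$
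G=(A,F,B,Y,J),\qquad U=(\eta,\nabla'\eta,\nabla u,G)
$$
as functions of $X$ with values in finite products of copies of $\C$ and $C[-d,0]$. The Banach space in which $U$ takes values is called $\EE$, and all such norms are denoted by $|\cdot|$. The above formulae state that
\begin{equation}
G=\QQ(U,U)+G_0,\label{quadratic}
\end{equation}
where $\QQ$ is a bounded symmetric bilinear map on $\EE$ and $G_0$ is smooth with compact support. All derivatives of $U$ are $O(\jb X^{-1-\alpha})$, so that all derivatives of $G$ are integrable.

Let $\hat U(k)=(2\pi)^{-2}\int U\ee^{-\ii k\cdot X}\dd X$. Solving \eqref{flat1}, \eqref{flat2} in the usual way shows that $\widehat{\nabla u}=(\ii k_1\hat u,\hat u_y,\ii k_3\hat u)$, where
\begin{align}
\hat u=\int_{-d}^0\bigg(&-\frac{\ii k\cdot\hat F'}{2\kappa}\big(\ee^{-\kappa|y-\tilde y|}+\ee^{\kappa(y+\tilde y)}\big)\nonumber\\
&+\frac{\hat F_2}{2}\big(\sgn(y-\tilde y)\ee^{-\kappa|y-\tilde y|}+\ee^{\kappa(y+\tilde y)}\big)\bigg)\dd\tilde y-\frac{\ii ck_1}{\kappa}\ee^{\kappa y}\hat\eta.\label{uhat}
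\end{align}
Substitution into \eqref{flat3} yields
\begin{equation}
g\hat\eta=M_2\hat G:=\hat B+\ii k\cdot\hat Y+\frac{ck_1}{\kappa}\int_{-d}^0\ee^{\kappa y}\big(k\cdot\hat F'+\ii\kappa\hat F_2\big)\dd y.\label{etahat}
\end{equation}
Equation \eqref{uhat} has the form $\hat U=M_0\hat G+M_1\hat\eta$, so that
\begin{equation}
\hat U=M\hat G,\qquad M=M_0+g^{-1}M_1M_2.\label{linear}
\end{equation}
In $\CC$ we take the square root $\kappa$ with $|\arg\kappa|<\frac\pi4$. For $b\in\C^2$ put $\|b\|=\max_\pm|b_1\pm\ii b_3|$.

\begin{lemma}\label{lem:M}
The functions $g$, $M_0$, $M_1$, $M_2$ are holomorphic in $\CC$.
\begin{itemize}
\item[(i)] The estimates $|M_j(k)|\lesssim1+|k|^2/|\kappa|$ hold for $k\in\CC$ with $|k|\le1$.
\item[(ii)] If $|\im k|$ is bounded and $|\re k|$ is large, then $|M_0|\lesssim1$, $|M_1|,|M_2|\lesssim|k|$ and $|g|\gtrsim|k|^2$, so that $M$ is bounded.
\item[(iii)] Let $\theta<1$. For small $\xi\in\R^2\setminus\{0\}$ the function $M$ extends holomorphically to the polydisc $\{\xi+b:\|b\|<\theta|\xi|\}$, with a bound independent of $\xi$.
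\end{itemize}
\end{lemma}
\begin{proof}
These facts are read off from \eqref{uhat} and \eqref{etahat}. For (ii) note that $\re\kappa\gtrsim|k|$. For (iii) note that $\kappa^2=(k_1+\ii k_3)(k_1-\ii k_3)$, so that $|\kappa|$ is comparable with $|\xi|$ and $g=1+O(|\xi|)$ in the polydisc.
\end{proof}

The hypothesis $c^2>2$ enters through the next lemma. We write $Z=\{k\in\CC:g(k)=0\}$, $Z_\R=Z\cap\R^2$ and $\Phi_\infty(k)=|\im k|/|\re k|$.

\begin{lemma}\label{lem:Z}
The differential of $g$ does not vanish on $Z$, and $Z\cap\{\Phi_\infty\le\theta\}$ is compact for each $\theta<1$. The restriction of $\Phi_\infty$ to $Z\setminus Z_\R$ has no critical points.
\end{lemma}
\begin{proof}
Compactness holds because $|\kappa|\gtrsim|k|$ and $g=1+\kappa^2+O(|k|)$ when $\Phi_\infty\le\theta$. Write $k=\ee^\mu(\cos\omega,\sin\omega)$ with $\mu=\mu_1+\ii\mu_2$, $\omega=\omega_1+\ii\omega_2$ and $|\mu_2|<\frac\pi4$. Then
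$$
g=2\ee^\mu(\cosh\mu-\Lambda\cos^2\omega),\qquad\frac{1+\Phi_\infty^2}{1-\Phi_\infty^2}=\frac{\cosh2\omega_2}{\cos2\mu_2},\qquad\Lambda=\tfrac12c^2>1.
$$
The differential of $g$ could vanish on $Z$ only if $\sinh\mu=\sin2\omega=0$, which would give $1=\Lambda\cos^2\omega\in\{0,\Lambda\}$.

The complex tangent line to $Z$ is spanned by $(\mathrm{d}\mu,\mathrm{d}\omega)=(\Lambda\sin2\omega,-\sinh\mu)$. The logarithmic differential of $\cosh2\omega_2/\cos2\mu_2$ is $2\im(\tanh2\omega_2\dd\omega+\tan2\mu_2\dd\mu)$. A non-real critical point thus satisfies $\tanh2\omega_2\sinh\mu=\Lambda\tan2\mu_2\sin2\omega$. The real part of this equation and the imaginary part of the equation for $Z$ are
\begin{align*}
(\tanh2\omega_2\cos\mu_2)\sinh\mu_1-(\Lambda\tan2\mu_2\cosh2\omega_2)\sin2\omega_1&=0,\\
(\sin\mu_2)\sinh\mu_1+(\tfrac12\Lambda\sinh2\omega_2)\sin2\omega_1&=0.
\end{align*}
The determinant of this system is positive since $(\mu_2,\omega_2)\ne(0,0)$, so that $\mu_1=0$ and $\sin2\omega_1=0$. The equation for $Z$ becomes $\cos\mu_2=\frac12\Lambda(1\pm\cosh2\omega_2)$. Its left-hand side lies in $(0,1]$, while its right-hand side is at least $\Lambda$ or at most $0$.
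\end{proof}

\section{Analyticity}\label{sec:anal}

In this section we show that $\hat U$ is holomorphic in a complex neighbourhood of $\R^2\setminus\{0\}$ (Theorem \ref{thm:anal}). We begin with its smoothness.

\begin{proposition}\label{prop:smooth}
The function $\hat U$ is smooth on $\R^2\setminus\{0\}$ and satisfies $|\partial^\beta\hat U(k)|\lesssim|k|^{-|\beta|}\jb k^{-j}$ for each multi-index $\beta$ and $j\in\N$.
\end{proposition}
\begin{proof}
We first recall a division property (see Agmon \cite{Agmon75}): if $w\in L^2$ has compact support in $\R^2\setminus\{0\}$ and $gw\in H^{s+1}$ with $s\ge0$, then $w\in H^s$. Indeed, use local coordinates $(p,q)$ with $q=g$ near $Z_\R$. The trace of $qw$ on $\{q=0\}$ vanishes because $w\in L^2$. Hence $w(p,q)=\int_0^1(\partial_q(qw))(p,tq)\dd t$, and the dilation $q\mapsto tq$ has norm at most $t^{-1/2}$ on $H^s$.

Let $\HH_s$ be the space of smooth functions $W$ with $\jb X^s|\partial^\beta W|\in L^2$ for all $\beta$. It is preserved by Fourier multipliers with smooth operator-valued symbols whose derivatives have a common polynomial order of growth, since such a symbol times a negative power of $\jb k$ has a rapidly decreasing kernel. Let $\psi$ be a smooth function equal to $1$ for $|k|\le1$ and $0$ for $|k|\ge2$, and put $S_\lambda=\psi(D/\lambda)$, $T_\lambda=I-S_\lambda$, where $D=-\ii\nabla'$.

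Suppose that $T_\lambda U\in\HH_s$ for every $\lambda>0$, as is the case for $s=0$. Since $T_\lambda$ annihilates $\QQ(S_{\lambda/4}U,S_{\lambda/4}U)$, we have
$$
T_\lambda G=T_\lambda\big(\QQ(T_{\lambda/4}U,U+S_{\lambda/4}U)+G_0\big)\in\HH_{s+1+\alpha}.
$$
Equation \eqref{etahat} and the division property give $T_\lambda\eta\in\HH_{s+\alpha}$, and then $T_\lambda U\in\HH_{s+\alpha}$. By induction $T_\lambda U$ is a Schwartz function for every $\lambda>0$.

It remains to treat small $k$. Take a small $\lambda_0$ and put $\lambda_j=2^{-j}\lambda_0$, $U_0=T_{\lambda_0}U$ and $U_j=(S_{\lambda_{j-1}}-S_{\lambda_j})U$ for $j\ge1$. By Lemma \ref{lem:M}(iii), $U_j=K_j*G$ for $j\ge1$, where $\|\jb{\lambda_jX}^sK_j\|_{L^1}$ is bounded in $j$ for each $s$. Telescoping \eqref{quadratic}, one finds that
$$
U_j=K_j*\Big(G_0+\sum_{i=0}^{j+2}\QQ(U_i,W_i)\Big),
$$
where $W_0=U+S_{\lambda_0}U$ and $W_i=S_{\lambda_{i-1}}U+S_{\lambda_i}U$. The bound $|U|\lesssim\jb X^{-1}$ implies that $|W_i|\lesssim\lambda_i\jb{\lambda_iX}^{-1}$, and $\jb{\lambda_jX}\lesssim\jb{\lambda_iX}$ for $i\le j+2$. If $\sup_j\|\jb{\lambda_jX}^sU_j\|_{L^1}$ is finite for some $s\ge0$, it is therefore finite for $s+1$. It is finite for $s=0$ because $G\in L^1$, and hence for all $s$. Thus $|\partial^\beta\hat U_j|\lesssim\lambda_j^{-|\beta|}$.
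\end{proof}

\begin{corollary}\label{cor:decay}
The estimates \eqref{decay} hold with $\alpha=1$, and $|\nabla'\eta|\lesssim\jb X^{-2}$.
\end{corollary}
\begin{proof}
Summing $|U_j|\lesssim\lambda_j^2\jb{\lambda_jX}^{-3}$ gives $|U|\lesssim\jb X^{-2}$. For $y\le-d$ we have $\widehat{\nabla u}(k,y)=\ee^{|k|(y+d)}\widehat{\nabla u}(k,-d)$. This function satisfies the estimates in Proposition \ref{prop:smooth} uniformly in $y$, and its $L^1$-norm is $O(\jb y^{-2})$.
\end{proof}

Equation \eqref{quadratic} may now be written as
\begin{equation}
\hat G=\hat U*\hat U+\hat G_0,\qquad(W_1*W_2)(k):=\int_{\R^2}\QQ(W_1(l),W_2(k-l))\dd l.\label{conv}
\end{equation}
The function $\hat G_0$ is entire and decreases rapidly when $\im k$ is bounded.

\begin{theorem}\label{thm:anal}
For each $\theta\in(0,1)$ there exists $\varepsilon>0$ such that $\hat U$ extends holomorphically to the set $\{|\im k|<\min(\theta|\re k|,\varepsilon)\}$, where $\jb k^3|\hat U(k)|$ is bounded.
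\end{theorem}

We prove this theorem by estimating Taylor polynomials of order $n$ uniformly in $n$. For a polynomial $a(t)=\sum_{j\le n}a_jt^j$ with coefficients in a normed space put $|a|_n=\sum_j|a_j|$. Products are truncated at order $n$, so that this norm is submultiplicative. An \emph{arc} is an expression $k+b$, where $k\in\R^2\setminus\{0\}$ and $b$ is a $\C^2$-valued polynomial with $b(0)=0$. For a function $W$ which is smooth near $k$ we define
$$
W(k+b)=\sum_{|\beta|\le n}\frac{\partial^\beta W(k)}{\beta!}b^\beta .
$$
For real $b$ this is the Taylor polynomial of $t\mapsto W(k+b(t))$. Identities between such expressions extend from real to complex $b$, since they are polynomial in the coefficients of $b$. We write $\|b\|=\max_\pm|b_1\pm\ii b_3|_n$, so that $|e\cdot b|_n\le\|b\|\le|e\cdot b|_n+|e^\perp\cdot b|_n$ for each real unit vector $e$.

At each $k^\star\in Z_\R$ introduce orthonormal coordinates $(k_\tau,k_\nu)$ centred at $k^\star$ and respectively tangent and normal to $Z_\R$. By Lemma \ref{lem:Z} there is $r_0\in(0,1)$, independent of $k^\star$, with the following properties. The complex polydisc $|k_\tau|,|k_\nu|\le2r_0$ lies in $\CC\cap\{|k|\ge r_0\}$. In this polydisc $Z$ is a graph $k_\nu=\gamma(k_\tau)$ with $|\gamma'|\le\frac12$, and $\tilde M=(k_\nu-\gamma(k_\tau))M$ is holomorphic and uniformly bounded. For real $k$ put
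$$
w_\star(k)=\tfrac54\big(1-r_0^{-1}\max(|k_\tau|,|k_\nu|)\big).
$$

\begin{definition}
Let $0<\lambda\le r_0/4$ and $0<\varepsilon\le\theta\lambda/3$. An arc $k+b$ is \emph{admissible} if it is of one of the following types.
\begin{itemize}
\item[(I)] $\|b\|\le\theta|k|$ and $|e\cdot b|_n\le\varepsilon$ for each real unit vector $e$.
\item[(II)] For some $k^\star\in Z_\R$ one has $w_\star(k)>0$ and $|b_\tau|_n,|b_\nu|_n\le\varepsilon w_\star(k)$.
\end{itemize}
\end{definition}

Writing $\rho(k)=\min(|k|,\lambda)$, we find that every admissible arc satisfies
\begin{equation}
\|b\|\le\theta\rho(k),\qquad|e\cdot b|_n\le\tfrac{5\sqrt2}{4}\varepsilon\le\tfrac{16}9\varepsilon.\label{arcs}
\end{equation}
Arcs of type II are included because they are preserved by projection onto $Z$.

\begin{lemma}\label{lem:split}
Let $k+b$ be admissible and $\chi(l)=\rho(l)/(\rho(l)+\rho(k-l))$. The arcs $l+\chi(l)b$ and $k-l+(1-\chi(l))b$ are admissible for all $l\ne0,k$. If $|l|\ge\lambda$, then $l+\frac12zb$ is admissible for all $z\in\C$ with $|z|\le\frac98$.
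\end{lemma}
\begin{proof}
The last assertion follows from \eqref{arcs}, and by symmetry it suffices to consider $l+\chi b$. The subadditivity of $\rho$ gives $\|\chi b\|\le\theta\rho(l)$. This arc is thus of type I if $k+b$ is of type I, if $\chi\le\frac12$, or if $k+b$ is of type II with $w_\star(k)\le1/\sqrt2$. In the remaining case $|k-l|<\lambda\le|l|$ and
$$
\chi=\frac{\lambda}{\lambda+|k-l|}\le1-\frac{|k-l|}{2\lambda}\le1-\frac{2|k-l|}{r_0}\le\frac{w_\star(l)}{w_\star(k)},
$$
so that the arc is of type II.
\end{proof}

Let $W=\nabla\hat U$ and $\varrho(k)=\min(|k|,1)$, and define
$$
N(s)=\sup\big\{\varrho(k)\jb k^3|W(k+sb)|_n:\ k+b\text{ is admissible}\big\},\qquad s\in[0,1].
$$
By Proposition \ref{prop:smooth} and \eqref{arcs}, the quantity $\varrho(k)\jb k^3W(k+sb)$ is a polynomial in $s$ whose coefficients are bounded for each fixed $n$. Hence $N$ is finite and continuous. The number $N(0)$ does not depend upon $n$, $\lambda$ or $\varepsilon$.

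\begin{lemma}\label{lem:N}
There is a constant $C$, independent of $n$, $\lambda$ and $\delta\in(0,1)$, such that
$$
N(s)\le C\big(1+(\lambda+\delta^2)N(s)^2\big),\qquad s\in[0,1],
$$
whenever $\varepsilon$ is smaller than a positive number which depends only upon $\lambda$ and $\delta$.
\end{lemma}
\begin{proof}
Replacing $b$ by $sb$ amounts to replacing $(\theta,\varepsilon)$ by $(s\theta,s\varepsilon)$, which does not worsen any estimate below. We therefore take $s=1$ and write $N=N(1)$ and $\Xi=1+(\lambda+\delta^2)N^2$. Let $k+b$ be admissible.

For $|l|\ge\lambda$ write $W(l+\frac12zb)=\sum_jz^jP_j$. Lemma \ref{lem:split} and Cauchy's inequalities give $\varrho(l)\jb l^3|P_j|_n\le(\frac89)^jN$. Proposition \ref{prop:smooth} bounds the same quantity by $C_j(\varepsilon/\lambda)^j$, with $C_j$ independent of $n$. Using the first bound for $j>j_0(\delta)$ and the second for $1\le j\le j_0(\delta)$, we obtain
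\begin{equation}
\varrho(l)\jb l^3|W(l+\tfrac12b)|_n\le N(0)+1+\delta N,\qquad|l|\ge\lambda,\label{half}
\end{equation}
for sufficiently small $\varepsilon$.

Since $\hat U$ has an integrable gradient, \eqref{conv} yields $\partial_i\partial_j\hat G=W_i*W_j+\partial_i\partial_j\hat G_0$. Furthermore
\begin{equation}
(W_i*W_j)(k+b)=\int_{\R^2}\QQ\big(W_i(l+\chi b),W_j(k-l+(1-\chi)b)\big)(1+b\cdot\nabla\chi)\dd l.\label{jetconv}
\end{equation}
For real $b$ and small $t$ this is the bi-Lipschitz change of variable $l\mapsto l+\chi(l)b(t)$. Differentiation in $t$ under the integral is justified by Proposition \ref{prop:smooth}, because $\chi=O(|l|)$ and $1-\chi=O(|k-l|)$. Note that $|\nabla\chi|\le1/\rho(k)$, so that $|b\cdot\nabla\chi|_n\le1$, and that
$$
\frac{\varrho(k)\jb k^3}{\varrho(l)\jb l^3\varrho(k-l)\jb{k-l}^3}\lesssim\Big(\frac1{\varrho(l)}+\frac1{\varrho(k-l)}\Big)\Big(\frac1{\jb l^3}+\frac1{\jb{k-l}^3}\Big).
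$$
The integral of the right-hand side is $O(1)$ over $\R^2$ and $O(\lambda)$ over the discs $|l|<\lambda$ and $|k-l|<\lambda$. In these discs we estimate both factors in \eqref{jetconv} using Lemma \ref{lem:split}. Outside them $\chi=\frac12$ and we use \eqref{half}. It follows that $\varrho(k)\jb k^3|\nabla^2\hat G(k+b)|_n\lesssim\Xi$. The functions $\jb k^3\hat G$ and $\jb k^3\nabla\hat G$ are bounded for real $k$ by \eqref{conv}, and $\|b\|\le\varrho(k)$. Taylor's formula along the admissible arcs $k+sb$ therefore gives
\begin{equation}
|\hat G(k+b)|_n+|\nabla\hat G(k+b)|_n+\varrho(k)|\nabla^2\hat G(k+b)|_n\lesssim\Xi\jb k^{-3}.\label{Gjets}
\end{equation}

Suppose that the arc is of type I and $\operatorname{dist}(k,Z_\R)\ge r_0/5$. Cauchy's inequalities show that $|M(k+b)|_n+\varrho(k)|\nabla M(k+b)|_n\lesssim1$. For small $k$ we use Lemma \ref{lem:M}(iii) with a larger value of $\theta$; otherwise $M$ is bounded in a complex ball of fixed radius about $k$. The required bound for $W=\nabla(M\hat G)$ now follows from \eqref{Gjets}.

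Every other admissible arc is of type II, since $w_\star(k)\ge1$ when $|k-k^\star|\le r_0/5$. The function $\tilde M\hat G=(k_\nu-\gamma(k_\tau))\hat U$ vanishes on $Z_\R$, so that
$$
\hat U=\int_0^1\big(\partial_{k_\nu}(\tilde M\hat G)\big)\circ\pi_s\dd s,\qquad\pi_s(k)=\big(k_\tau,\ sk_\nu+(1-s)\gamma(k_\tau)\big),
$$
for real $k$ with $w_\star(k)>0$. We have $w_\star(\pi_s(k))\ge w_\star(k)$ and
$$
|\gamma(k_\tau+b_\tau)-\gamma(k_\tau)|_n\le(\tfrac12+O(\varepsilon))|b_\tau|_n\le|b_\tau|_n,
$$
so that $\pi_s(k+b)$ is again of type II. Differentiating the formula for $\hat U$ once and applying \eqref{Gjets} to these arcs, we find that $|W(k+b)|_n\lesssim\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anal}]
Put $N_\star=2(C+N(0))$. Choose $\lambda$ and $\delta$ so that $C(\lambda+\delta^2)N_\star^2<\frac12N_\star$, and then choose $\varepsilon$ as in Lemma \ref{lem:N}. The value $N(s)=N_\star$ is impossible, so that $N(1)<N_\star$ for every $n$ by continuity.

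Taking $b(t)=tb_0$ and letting $n\to\infty$, we obtain
$$
\sum_{j=0}^\infty\frac{|(b_0\cdot\nabla)^jW(k)|}{j!}\le\frac{N_\star}{\varrho(k)\jb k^3},\qquad\|b_0\|\le\min(\theta|k|,\varepsilon).
$$
Thus $\hat U$ is real analytic. Its Taylor series at $k$ converges in the polydisc $\{k+b_0:\|b_0\|<\min(\theta|k|,\varepsilon)\}$ to a function which is $O(\jb k^{-3})$. These polydiscs are convex and invariant under complex conjugation, so that any nonempty intersection of two of them contains a real open set. The extensions therefore agree. The polydiscs cover the stated set because $\|\ii e\|=|e|$ for real $e$.
\end{proof}

\section{Continuation}\label{sec:cont}

The purpose of this section is to prove the following theorem.

\begin{theorem}\label{thm:cone}
The function $\hat U$ extends holomorphically to $\CC$. For all $\theta<1$ and $R>0$ the function $\jb k^3|\hat U(k)|$ is bounded on $\{k\in\CC:|\im k|\le\theta|\re k|,\ |\im k|\le R\}$.
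\end{theorem}

We use domains which contain, with each point $k$, the segment from $\re k$ to $k$. Extensions to different domains of this kind agree, and they satisfy $g\hat U=(gM)\hat G$. Recall that $\hat G$ is a component of $\hat U$. The first step is to deform the contour in \eqref{conv}.

\begin{lemma}\label{lem:contour}
Let $\rho$ be a bounded Lipschitz function with $0<\rho(\xi)\le|\xi|$ for $\xi\ne0$, and write $\Omega^\vartheta=\{k\in\CC:|\im k|\le\vartheta\rho(\re k)\}$. Suppose that $\hat U$ is holomorphic in $\{|\im k|<\rho(\re k)\}$ and $O(\jb k^{-3})$ in $\Omega^\vartheta$ for each $\vartheta<1$. Let $\zeta(l)=l+\omega(l)$, where $\omega:\R^2\to\C^2$ is bounded and Lipschitz and the Lipschitz constant of $\re\omega$ is less than one. If for some $\vartheta<1$ the set $\Omega^\vartheta$ contains $k$ and, for almost all $l$, both $\zeta(l)$ and $k-\zeta(l)$, then
$$
\hat G(k)=\hat G_0(k)+\int_{\R^2}\QQ\big(\hat U(\zeta(l)),\hat U(k-\zeta(l))\big)\det\mathrm{d}\zeta(l)\dd l .
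$$
\end{lemma}
\begin{proof}
Replace $k$ and $\zeta$ by $\re k+t\im k$ and $\re\zeta+t\im\zeta$. For $t$ in a thin neighbourhood of the segment $[0,\ii]$ all the arguments remain in $\Omega^{\vartheta'}$ for some $\vartheta'<1$, so that both sides are holomorphic in $t$. They agree for small real $t$ by \eqref{conv} and a change of variable.
\end{proof}

Fix $\theta_\star<\theta_+<1$, and let
$$
\DD^0=\{|\im k|<\min(\theta_+|\re k|,\varepsilon)\}
$$
be the domain supplied by Theorem \ref{thm:anal}. For $L\ge1$ define
$$
\rho_L(\xi)=\frac{|\xi|}{1+|\xi|/L},\qquad\Phi(k)=\frac{|\im k|}{\rho_L(\re k)}=\Phi_\infty(k)+\frac{|\im k|}{L},\qquad\DD_\theta=\{k\in\CC:\Phi(k)<\theta\}.
$$
By Lemma \ref{lem:Z} we may take $L$ so large that $\Phi|_Z$ has no critical points in the compact set $Z\cap\{\Phi_\infty\le\theta_\star,\ |\im k|\ge\varepsilon/2\}$. Since $1-\rho_L(\xi)/L=(1+|\xi|/L)^{-1}$, the function $\rho_L$ is strictly subadditive:
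\begin{equation}
\rho_L(\xi)\le\rho_L(l)+\rho_L(\xi-l)-L^{-1}\rho_L(l)\rho_L(\xi-l).\label{subadd}
\end{equation}
Call $\theta$ \emph{good} if $\hat U$ extends holomorphically to $\DD_\theta$ and $\jb k^3|\hat U|$ is bounded there. Small values of $\theta$ are good, because $\DD_\theta\subseteq\DD^0$ for such values.

\begin{lemma}\label{lem:local}
Let $\theta\in(0,\theta_\star)$ and suppose that all smaller values are good. There exist $\tau,C>0$ such that, whenever $\Phi(k^\star)=\theta$ and $|\im k^\star|\ge\varepsilon/2$, the function $\hat U$ extends holomorphically from $\DD_\theta\cap B_\tau(k^\star)$ to the ball $B_\tau(k^\star)$, where it is bounded by $C\jb{k^\star}^{-3}$.
\end{lemma}
\begin{proof}
By compactness it suffices to find $\tau$ and $C$ for each $k^\star$, uniformly for large $|k^\star|$. All constants below have this uniformity by Lemma \ref{lem:M}(ii).

\emph{Coordinates.} Write $\xi=\re k^\star$, so that $|\xi|\ge\varepsilon/2$. The function $\Phi$ has bounded derivatives near $k^\star$, and $\mathrm{d}\Phi[k^\star](\ii\im k^\star)=\theta$, so that $|\mathrm{d}\Phi[k^\star]|\ge\theta/L$. Let $p$ be the complex affine function with $p(k^\star)=0$ and
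\begin{equation}
\Phi(k)=\theta+\re p(k)+O(|k-k^\star|^2).\label{Phi}
\end{equation}
If $k^\star\in Z$ put $q=g$. The differentials $\mathrm{d}p$ and $\mathrm{d}q$ are then linearly independent over $\C$, because $k^\star$ is not a critical point of $\Phi|_Z$. Otherwise let $q$ be a complex affine function which vanishes at $k^\star$ and has a unit gradient orthogonal to that of $p$. In both cases $(p,q)$ are holomorphic coordinates centred at $k^\star$.

\emph{An equation of Volterra type.} Consider the contour
$$
\zeta(l)=l+\frac{\ii\rho_L(l)}{\rho_L(l)+\rho_L(\xi-l)}\im k^\star .
$$
It satisfies $k^\star-\zeta(l)=\zeta(\xi-l)$ and $|\zeta(l)|\le2|l|$, and $\im\zeta$ has Lipschitz constant at most $\theta$. Inequality \eqref{subadd} gives
\begin{equation}
\Phi(\zeta(l))=\Phi(k^\star-\zeta(l))\le\theta-\delta_0\min(|l|,|\xi-l|,1)\label{inward}
\end{equation}
with $\delta_0>0$. In view of \eqref{Phi} there are $\delta_1,C_1>0$ such that, for small $l$ and $k$ near $k^\star$, replacing $k$ by $k-\zeta(l)$ decreases $\re p$ by at least $\delta_1|l|$ and changes $p$ and $q$ by at most $C_1|l|$.

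Choose a uniformly Lipschitz function $\psi:\R^2\to[0,1]$ with $\psi(l)=0$ for $|l|\le\varepsilon/8$ and $\psi(\xi-l)=1-\psi(l)$. Put
$$
\zeta_k(l)=\zeta(l)+\psi(l)(k-k^\star),
$$
so that $k-\zeta_k(l)=\zeta_k(\xi-l)$. Let $\lambda<\varepsilon/8$ be small and ${\mathcal O}=B_{\delta_2\lambda}(k^\star)$, where $\delta_2$ is a small constant. If $k\in{\mathcal O}$ and $|l|,|\xi-l|\ge\lambda$, then $\zeta_k(l)$ and $k-\zeta_k(l)$ lie in $\DD_{\theta-\delta_0\lambda/2}$. This follows from \eqref{inward}, since $\zeta_k(l)=\zeta(l)$ for $|l|\le\varepsilon/8$ and $\Phi$ is uniformly Lipschitz near the rest of the contour. Hence
$$
H(k)=\hat G_0(k)+\int_{|l|,|\xi-l|\ge\lambda}\QQ\big(\hat U(\zeta_k(l)),\hat U(k-\zeta_k(l))\big)\det\mathrm{d}\zeta_k(l)\dd l
$$
is holomorphic in ${\mathcal O}$ and bounded by $C_\lambda\jb{k^\star}^{-3}$.

Let $\sigma=\delta_3\lambda$, where $\delta_3$ is another small constant, and suppose that $k\in{\mathcal O}$ and $\re p(k)<-\sigma$. For $|l|<\lambda$ we have $\zeta(l)\in\DD^0$, while $k$ and $k-\zeta(l)$ lie in $\DD_{\theta-\sigma/2}$ by \eqref{Phi} if $\lambda$ is small. Lemma \ref{lem:contour} applies to the contour $\zeta_k$ with $\rho=\max(\theta\rho_L,\min(\theta_+|\cdot|,\varepsilon))$. The discs about $0$ and $\xi$ make equal contributions, so that
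\begin{equation}
\hat G(k)=H(k)+\int_{|l|<\lambda}K(l)\hat U(k-\zeta(l))\dd l,\qquad K(l)=2\det\mathrm{d}\zeta(l)\,\QQ(\hat U(\zeta(l)),\cdot).\label{volterra}
\end{equation}
The operators $K(l)$ are bounded independently of $\lambda$, because $\hat U$ is bounded in $\DD^0$.

\emph{Solution of the equation.} For $s\ge0$ define
$$
{\mathcal V}_s=\{|p|,|q|<2\sigma+C_1s,\ \re p<\sigma-\delta_1s\},\qquad{\mathcal V}_s^-={\mathcal V}_s\cap\{\re p<-\sigma\}.
$$
The map $k\mapsto k-\zeta(l)$ takes ${\mathcal V}_s$ into ${\mathcal V}_{s+|l|}$ and ${\mathcal V}_s^-$ into ${\mathcal V}_{s+|l|}^-$. Put $s_0=2\sigma/\delta_1$, so that ${\mathcal V}_s={\mathcal V}_s^-$ for $s\ge s_0$, and choose $\delta_3$ so that ${\mathcal V}_s\subseteq{\mathcal O}$ for $s\le s_0$. For small $\lambda$ we have ${\mathcal V}_s^-\subseteq\DD_{\theta-\sigma/2}$ for all $s\le s_0+\lambda$.

For a bounded holomorphic function $w$ on ${\mathcal V}_s$ or ${\mathcal V}_s^-$, $s\le s_0$, define $Tw=Mw$ if $k^\star\notin Z$, and
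$$
(Tw)(p,q)=\frac{(gMw)(p,q)-(gMw)(p,0)}{q}
$$
if $k^\star\in Z$. The maximum principle in $q$ shows that $T$ has norm $O(\sigma^{-1})$ in the supremum norm. It commutes with restriction from ${\mathcal V}_s$ to ${\mathcal V}_s^-$. Moreover $T\hat G=\hat U$ on ${\mathcal V}_s^-$, because $gM\hat G=g\hat U$ there.

Now consider the system
\begin{equation}
w_s=T\Big(H+\int_{|l|<\lambda}K(l)\,w_{s+|l|}(\cdot-\zeta(l))\dd l\Big),\qquad0\le s<s_0,\label{system}
\end{equation}
in which $w_s$ is prescribed to be $\hat U$ for $s\ge s_0$. The unknown is a bounded Borel function of $(s,k)$ which is holomorphic in $k\in{\mathcal V}_s$. The right-hand side is an affine map with Lipschitz constant $O(\lambda^2/\sigma)=O(\lambda)$. For a sufficiently small fixed $\lambda$ the system thus has a unique solution, and this solution is $O(\jb{k^\star}^{-3})$.

The same argument gives uniqueness on the sets ${\mathcal V}_s^-$, where $w_s=\hat U$ is a solution by \eqref{volterra}. Hence $w_0$ is holomorphic in the neighbourhood ${\mathcal V}_0$ of $k^\star$ and equals $\hat U$ in ${\mathcal V}_0^-$. Any point of $\DD_\theta$ with $|p|,|q|<\sigma/2$ is joined to ${\mathcal V}_0^-$ within ${\mathcal V}_0\cap\DD_\theta$ by decreasing $\re p$. Therefore $w_0=\hat U$ at all such points.
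\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Suppose that the supremum $\theta$ of the good values is less than $\theta_\star$, and apply Lemma \ref{lem:local}. If two of the balls $B_{\tau/3}(k^\star)$ meet, the corresponding balls of radius $\tau$ have a convex intersection which contains an open subset of $\DD_\theta$. The extensions to the smaller balls are thus compatible.

Let $\delta$ be small and $k\in\DD_{\theta+\delta}\setminus\DD_\theta$. The segment from $\re k$ to $k$ leaves $\DD_\theta$ at a point $k^\star$ with $|k-k^\star|\le\delta L$. If $|\im k^\star|\ge\varepsilon/2$, then $k\in B_{\tau/3}(k^\star)$; otherwise $k\in\DD^0$. Continuation along these segments shows that $\theta+\delta$ is good, which is a contradiction. All $\theta<\theta_\star$ are therefore good. The theorem follows because $\theta_\star<1$ is arbitrary and $L$ may be taken arbitrarily large.
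\end{proof}

\section{The long-wave limit}\label{sec:limit}

We complete the proof by approaching the origin along $Z$. For small real $s$ let $\kappa_1(s)\ge0$ be the root of $\kappa_1+\kappa_1^3=c^2s^2$, and define
$$
m(s)=s\big(1-\kappa_1^2/s^2\big)^{1/2}=s-\tfrac12c^4s^3+O(s^5).
$$
For $s>0$ the point $k(s)=(s,\ii m(s))$ lies in $Z$, and $\kappa=\kappa_1(s)$ there. This arc is tangent to the boundary of $\CC$ at the origin, so that the bounds in Theorem \ref{thm:cone} do not apply to it and a separate estimate is needed.

\begin{lemma}\label{lem:Mlow}
Suppose that $k$ is small, $k_1\in\R\setminus\{0\}$ and $k_3=a+\ii b$ with $|b|<m(|k_1|)$. Then
$$
|M(k)|\lesssim1+\frac{|k_1|^3}{|a|+m(|k_1|)-|b|}.
$$
\end{lemma}
\begin{proof}
Write $m=m(|k_1|)$ and $\kappa_1=\kappa_1(k_1)$. Since $\re\kappa^2\ge\kappa_1^2+a^2$, we have $|\kappa|\gtrsim|k|^2$, so that $M_0$, $M_1$, $M_2$ are bounded by Lemma \ref{lem:M}(i). Furthermore
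$$
g=\frac{\kappa-\kappa_1}{\kappa}(1+\kappa^2+\kappa\kappa_1+\kappa_1^2),
$$
whence $|g|^{-1}\lesssim1+\kappa_1/|\kappa-\kappa_1|\lesssim1+\kappa_1^2/|\kappa^2-\kappa_1^2|$. Finally $\kappa_1\lesssim k_1^2$ and
$$
|\kappa^2-\kappa_1^2|=|k_3-\ii m||k_3+\ii m|\gtrsim m(|a|+m-|b|).\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:limit}
The function $\hat G(k(s))$ converges to $\hat G(0)$ as $s\downarrow0$.
\end{proposition}
\begin{proof}
For small $\lambda>0$ put $w(s)=m(\min(|s|,\lambda))$. The constants below do not depend upon $\lambda$. Since $m'(s)\gtrsim1$ and $-m''(s)\gtrsim s$ for small $s>0$, we have
\begin{equation}
w(p)+w(q)-w(p+q)=\int_0^p\big(w'(s)-w'(s+q)\big)\dd s\gtrsim\min(p,\lambda)\min(q,\lambda)^2\label{defect}
\end{equation}
for $0\le p\le q$. For $\theta\in[0,1)$ define
$$
\Pi_\theta=\{k:k_1\in\R\setminus\{0\},\ |\re k|\le2\lambda,\ |\im k_3|\le\theta w(k_1)\},\qquad N(\theta)=\sup_{\Pi_\theta}|\hat G|.
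$$
By Theorem \ref{thm:cone} and Cauchy's inequalities, $\hat G$ and $|k|\nabla\hat G$ are bounded on $\Pi_\theta$. Hence $N$ is finite and continuous on $[0,1)$, and $N(0)\le\|\hat G\|_{L^\infty(\R^2)}$.

For $k\in\Pi_\theta$ we apply Lemma \ref{lem:contour} to the contour
$$
\zeta(l)=\Big(l_1,\ l_3+\frac{\ii w(l_1)}{w(l_1)+w(k_1-l_1)}\im k_3\Big),
$$
whose Jacobian determinant is $1$. Each of the points $\zeta(l)$, $k-\zeta(l)$ either lies in $\Pi_\theta$, or has real part larger than $2\lambda$ and imaginary part at most $\lambda$ in modulus. In the second case $|\hat U|\lesssim\jb{\cdot}^{-3}$ at that point, by Theorem \ref{thm:cone} with $\theta=\frac12$ and $R=1$. Both points are of the second kind when $|l|>4\lambda$, so that this region contributes $O(1)$.

Now let $|l|\le4\lambda$, and denote the numbers $|l_1|$, $|k_1-l_1|$ by $p\le q$. Since $|k_1|\le p+q$, inequality \eqref{defect} shows that
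$$
\frac{w(k_1)}{w(p)+w(q)}\le1-\delta_0\,pq
$$
for some $\delta_0>0$. Suppose that the point with first coordinate $\pm p$ lies in $\Pi_\theta$. It then satisfies $m-|b|\gtrsim p^2q\ge p^3$ in the notation of Lemma \ref{lem:Mlow}, so that $|\hat U|\lesssim N(\theta)$ there. If the point with first coordinate $\pm q$ lies in $\Pi_\theta$, it satisfies $m-|b|\gtrsim pq^2$, so that
$$
|\hat U|\lesssim N(\theta)\Big(1+\frac{q^3}{|a|+pq^2}\Big)\lesssim N(\theta)\Big(1+\frac{\lambda^2}{\sqrt{p|a|}}\Big)
$$
there, where $a$ is $l_3$ or $\re k_3-l_3$. The region $|l|\le4\lambda$ thus contributes $O(\lambda^2(1+N(\theta))^2)$. Altogether
$$
N(\theta)\le C\big(1+\lambda^2(1+N(\theta))^2\big),
$$
and for small $\lambda$ it follows by continuity that $N(\theta)\lesssim1$ uniformly over $\theta<1$.

For $0<s<\lambda$ take $k=(s,\ii\theta m(s))$ and let $\theta\uparrow1$. Since $\hat G$ is continuous at $k(s)\in\CC$, we obtain
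$$
\Big|\hat G(k(s))-\hat G_0(k(s))-\int_{|l|>4\lambda}\QQ\big(\hat U(\zeta(l)),\hat U(k(s)-\zeta(l))\big)\dd l\Big|\lesssim\lambda^2,
$$
where $\zeta$ is now the contour for $k(s)$. As $s\downarrow0$ the integral converges to that of $\QQ(\hat U(l),\hat U(-l))$ over the same region, by dominated convergence. Comparison with \eqref{conv} at $k=0$ gives $\limsup_{s\downarrow0}|\hat G(k(s))-\hat G(0)|\lesssim\lambda^2$, and $\lambda$ is arbitrarily small.
\end{proof}

\begin{corollary}\label{cor:zero}
The identity $c\int_{\R^2}B+\int_\Sigma F_1=0$ holds.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:cone}, equation \eqref{etahat} holds throughout $\CC$ with $\hat\eta$ holomorphic. Its right-hand side therefore vanishes at $k(s)$. Along this arc $ck_1k/\kappa\to c^{-1}(1,\ii)$, so that Proposition \ref{prop:limit} yields
$$
\hat B(0)+\frac1c\int_{-d}^0\big(\hat F_1(0,y)+\ii\hat F_3(0,y)\big)\dd y=0.
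$$
The result is the real part of this equation.
\end{proof}

It remains to express this quantity in physical variables (cf.\ Wheeler \cite{Wheeler18}).

\begin{lemma}\label{lem:dipole}
One has
$$
c\int_{\R^2}B+\int_\Sigma F_1=-c\int_SPn_2\dd S-\frac1c\int_\Omega|\nabla\varphi|^2.
$$
\end{lemma}
\begin{proof}
By Corollary \ref{cor:decay}, $\varphi=O(r^{-1})$ and $\nabla\varphi=O(r^{-2})$ on $\Gamma_r$. Below $o(1)$ refers to the limit $r\to\infty$. The difference of volumes ${\mathcal M}=|\Omega_r|-|\tilde\Omega_r|$ is constant for large $r$, and the divergence theorem gives
$$
{\mathcal M}=\int_{S_r}xn_1+\int_{|X|<r}x\eta_x=\int_{S_r}yn_2-\int_{|X|<r}\eta,\qquad\int_\Omega|\nabla\varphi|^2=c\int_S\varphi n_1.
$$

The field $V-f=\nabla u-F$ is divergence free, and its vertical component at $y=0$ is $-c\eta_x$. Writing $F_1=u_x-\dv(x(V-f))$ and then applying Green's identity to $x$ and $\varphi$ in $\Omega_r$, we find that
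\begin{align*}
\int_{\Sigma_r}F_1&=\int_{\Gamma_r}(\varphi\nu_1-x\partial_\nu\varphi)+c\int_{|X|<r}x\eta_x+o(1)\\
&=-\int_{S_r}\varphi n_1+c\int_{S_r}xn_1+c\int_{|X|<r}x\eta_x+o(1).
\end{align*}
Hence $\int_\Sigma F_1=c{\mathcal M}-c^{-1}\int_\Omega|\nabla\varphi|^2$.

The field $(c\varphi_x-\frac12|\nabla\varphi|^2)(0,1,0)+\varphi_y(\nabla\varphi-(c,0,0))$ is also divergence free, and its second term is tangent to $S$. Therefore
$$
\int_{S_r}\big(c\varphi_x-\tfrac12|\nabla\varphi|^2\big)n_2=c\int_{\Gamma_r}(\varphi_y\nu_1-\varphi_x\nu_2)+o(1)=c\int_{|X|<r}u_x|_{y=0}+o(1).
$$
The integral $\int_{S_r}(\dv_Sn)n_2$ reduces to a boundary term which is $O(r^{-1})$. Multiplying \eqref{WW3} by $n_2$, integrating and using \eqref{flat3}, we obtain
$$
\int_SPn_2=\lim_{r\to\infty}\int_{|X|<r}(cu_x|_{y=0}-\eta)-{\mathcal M}=-\int_{\R^2}B-{\mathcal M}.
$$
The lemma follows by eliminating ${\mathcal M}$.
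\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:identity}]
Identity \eqref{identity} follows from Corollary \ref{cor:zero} and Lemma \ref{lem:dipole}. If $P=0$, it shows that $\varphi$ is constant, so that $n_1=0$ by \eqref{WW2}. The surface $S$ is then a union of lines parallel to the $x$-axis. Each of them lies in $\{y=0\}$ because $\eta\to0$ at infinity, and so $\Omega=\{y<0\}$.
\end{proof}

Finally we confirm that the speed limit is optimal in the class of solutions considered here. Buffoni, Groves \& Wahl\'en \cite[Theorem 1.1 and \S2]{BGW22} prove that for each $c<\sqrt2$ sufficiently close to $\sqrt2$ there are nontrivial solutions with $P=0$ and $\Omega=\{y<\eta\}$, for which $\eta\in H^3(\R^2)$ is uniformly small and $\nabla\varphi\in H^2(\Omega)$. The following decay argument is of the type used by Bona \& Li \cite{BL97}.

\begin{proposition}\label{prop:sharp}
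These solutions are fully localised in the sense of Definition \ref{def:loc}.
\end{proposition}
\begin{proof}
The functions $\nabla'\eta$ and $\nabla\varphi$ are bounded and uniformly H\"older continuous. Schauder estimates, applied alternately to \eqref{WW3} and to \eqref{WW1}, \eqref{WW2}, show that all their derivatives are bounded. Equations \eqref{quadratic} and \eqref{linear} hold with $G_0=0$, since no modification of $\eta$ or $\varphi$ is needed. As $U\in L^2(\R^2,\EE)$, interpolation on unit discs shows that $a_j=\sum_{|\beta|\le j}|\partial^\beta U|$ belongs to $L^3$ for every $j$.

For $c^2<2$ the function $g$ has no real zeros. By Lemma \ref{lem:M} and a dyadic decomposition, the kernel of $\jb k^{-4}M(k)$ is $O(\jb X^{-2})$. Hence
\begin{equation}
a_j\lesssim\jb\cdot^{-2}*(a_{j+4}a_j),\qquad j\ge4.\label{tail}
\end{equation}
Multiply by the weight $w_R=\min(\jb X,R)^{3/5}$, which satisfies $w_R(X)\lesssim\jb{X-\tilde X}^{3/5}w_R(\tilde X)$ uniformly in $R$. Since $\jb\cdot^{-7/5}\in L^{3/2}$, Young's inequality gives $\|w_Ra_j\|_{L^3}\lesssim\|a_{j+4}w_Ra_j\|_{L^{3/2}}$. Splitting $a_{j+4}$ into a compactly supported part and a part which is small in $L^3$, we find that $\|w_Ra_j\|_{L^3}$ is bounded uniformly in $R$. Thus $\jb X^{3/5}a_j\in L^3$ for all $j$.

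Because $\jb\cdot^{-4/5}\in L^3$, a further application of \eqref{tail} gives $|U|\lesssim\jb X^{-6/5}$. For $y<-d$ the function $\nabla\varphi$ is the Poisson integral of its trace at $y=-d$, so that \eqref{decay} holds with $\alpha=\frac15$.
\end{proof}

\end{document}
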